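\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\BF}{{\mathbb{F}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\Fbar}{\overline{\BF}_q}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The order of magnitude of the maximum number of points on a curve]
{The order of magnitude of the maximum number of points\\
on a curve over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By Weil's theorem, a curve of genus $g$ over $\BF_q$ has at most
$q+1+2g\sqrt q$ rational points. We show that there is an absolute constant
$c>0$ such that, for every square $q$ and every $g$, some curve of genus $g$
over $\BF_q$ has at least $q+1+cg\sqrt q$ points. The same holds for all finite
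fields of any one characteristic, with a constant that depends only on the
characteristic. We also show that over every non-prime field $\BF_{p^n}$ there
are curves of every genus $g$ with at least $g\,p^{\lfloor n/2\rfloor}/3000$
points.
\end{abstract}

\maketitle

\section{Introduction}

Let $N_q(g)$ be the largest number of rational points on a curve\footnote{
  All curves are smooth, projective, and geometrically irreducible. A curve
  given by equations or as a fiber product is understood to be the smooth
  projective model.}
of genus $g$ over $\BF_q$, and put
\[
\Delta_q(g)=N_q(g)-(q+1).
\]
Weil's theorem says that $\Delta_q(g)\le 2g\sqrt q$. How close this is to the
truth has been studied mainly in three situations. When $q$ and $g$ are both
small one can look for exact values; for example, Howe~\cite{Howe} shows that
$N_4(8)$ is $22$ or~$23$. When $g$ is fixed and $q\to\infty$, Bergstr\"om, Howe,
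Lorenzo Garc\'ia, and Ritzenthaler~\cite{BHLR} deduce from Katz--Sarnak theory
that $\Delta_q(g)\sim 2g\sqrt q$. When $q$ is fixed and $g\to\infty$, one studies
the upper and lower limits $A(q)$ and $A^-(q)$ of $N_q(g)/g$. Drinfel'd and
Vl\u adu\c t~\cite{DV} proved that $A(q)\le\sqrt q-1$, and by work of
Ihara~\cite{Ihara} equality holds for square~$q$. Bassa, Beelen, Garcia, and
Stichtenoth~\cite{BBGS} gave a lower bound of order $p^m$ for $A(p^{2m+1})$.
Elkies, Howe, Kresch, Poonen, Wetherell, and Zieve~\cite{EHKPWZ} answered a
question of Serre by showing that $A^-(q)>0$, and for square $q$ they proved that
$A^-(q)\ge(\frac12-o(1))\sqrt q$.

Weil's bound holds for all $q$ and $g$ at once, and the known lower bounds that
share this feature are much weaker. The best ones we are aware of are
\begin{equation}
\label{E:old}
\Delta_q(g)>4\sqrt q-32\quad(g\ge2)
\text{\qquad and\qquad}
N_q(g)>d\,g\log q,
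\end{equation}
where $d>0$ is an absolute constant; the first is from~\cite{BHLR} and the second
is from~\cite[\S3.2]{EHKPWZ}. Over fields of square order there are many curves
that attain Weil's bound, but the genera of the known examples depend on the
arithmetic of $q$, for instance on the divisors of $\sqrt q+1$.

In this paper we determine the order of magnitude of $\Delta_q(g)$, uniformly in
both variables, for all square $q$ and for all $q$ of any given characteristic.
It is the order given by Weil's bound.

\begin{theorem}
\label{T:main}
There is an absolute constant $c>0$ such that the following hold for every
$g\ge0$.
\begin{itemize}
\item[\textup{(a)}] If $q$ is a square, then
\[
q+1+c\,g\sqrt q\ \le\ N_q(g)\ \le\ q+1+2g\sqrt q.
\]
\item[\textup{(b)}] If $q$ is any power of the prime $p$, then
\[
q+1+c\,p^{-3/2}g\sqrt q\ \le\ N_q(g)\ \le\ q+1+2g\sqrt q.
\]
\end{itemize}
\end{theorem}

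One step in the proof shows that the bound of~\cite{BBGS} holds, up to an
absolute constant, in every genus.

\begin{theorem}
\label{T:linear}
If $q=p^n$ with $n\ge2$, then $N_q(g)\ge g\,p^{\lfloor n/2\rfloor}/3000$ for
every $g\ge0$. In particular, $A^-(q)\ge p^{\lfloor n/2\rfloor}/3000$.
\end{theorem}

We have not tried to optimize the constants.

We follow the strategy of~\cite{EHKPWZ}: double covers make it possible to raise
the genus to any value at least four times as large without losing points, so it
is enough to find a good curve whose genus is within a bounded factor of any
given number. For a single field a good tower does this. As $q$ varies it does
not, because the steps of the towers have degrees that grow with~$q$, and because
the towers give nothing when $g$ is smaller than $\sqrt q$. For square $q$ some
cases can be treated with known curves, using modular curves when $q=p^2$ and $g$
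is large compared to~$p$, and Artin--Schreier steps when $p$ is bounded. In
general we need covers with many split points whose degree can be chosen freely,
and we obtain these from isogenies of elliptic curves.

There are two such constructions. For large genus we pull back an isogeny along
two different maps that agree, up to a power of Frobenius, on rational points.
This extends an idea of Stepanov~\cite{Stepanov}, who used two polynomials related
in this way to produce large quadratic character sums. For small genus and
$q=r^2$ we take an isogeny over $\BF_r$ in which every $\BF_r$-point splits over
$\BF_q$, and we average over a family of double covers. The remaining cases use
more familiar tools, namely moments of character sums and quotients of the
Artin--Schreier curves studied by van der Geer and van der Vlugt~\cite{GV} and
in~\cite{BHMSSV}.

Two natural questions remain open. We do not know whether the dependence on $p$
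in Theorem~\ref{T:main}(b) can be removed; removing it would give
$A(p)\ge c\sqrt p$ for primes~$p$, whereas the known lower bounds have order
$\log p$. And our methods do not decide whether $A^-(q)=\sqrt q-1$ for
square~$q$.

\section{Collecting the tools}
\label{S:tools}

Throughout, $q=p^n$ with $p$ prime, and
\[
r=p^{\lfloor n/2\rfloor},\qquad s=p^{\lceil n/2\rceil},
\]
so that $rs=q$. We write $X\gg Y$ to mean that $X\ge cY$ for some positive
constant $c$ that is absolute; in particular, it does not depend on~$p$.

We use two results from the literature.

\begin{lemma}[{\cite[Proposition~3.1]{EHKPWZ}}]
\label{L:raise}
If $C$ is a curve of genus $h$ over $\BF_q$ and $g\ge4h$, then
$N_q(g)\ge\#C(\BF_q)$.
\end{lemma}

Taking $C=\BP^1$ shows that $\Delta_q(g)\ge0$ for all $q$ and~$g$.

\begin{lemma}[\cite{BBGS}]
\label{L:tower}
Suppose $n\ge2$. There are curves $T_1,T_2,\ldots$ over $\BF_q$ and separable
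maps $T_i\to\BP^1$ of degrees $d_i$ with the following properties.
\begin{itemize}
\item[\textup{(a)}] We have $d_1=1$ and $d_i<d_{i+1}\le(q/2)d_i$.
\item[\textup{(b)}] The map $T_i\to\BP^1$ is unramified outside $\{0,\infty\}$,
and every point of $\BF_q^*$ splits completely.
\item[\textup{(c)}] The genus of $T_i$ is at most
$\displaystyle 1+\frac{d_i}{2}\Bigl(\frac{q-1}{r-1}+\frac{q-1}{s-1}\Bigr)$,
which is at most $3sd_i$.
\end{itemize}
\end{lemma}

This is the tower of~\cite{BBGS} for the extension $\BF_q/\BF_r$ and the
partition $2=1+1$ when $n$ is even, and for the extension $\BF_q/\BF_p$ and the
partition $n=\lfloor n/2\rfloor+\lceil n/2\rceil$ when $n$ is odd. See
Corollary~2.4, Proposition~3.1, Corollary~3.2, and the estimates around the Main
Claim in \S3 of that paper. For even $n$ the tower goes back to Garcia and
Stichtenoth~\cite{GS}.

We also use two standard facts. First, if two separable covers of $\BP^1$ have
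disjoint branch loci, then their fiber product is geometrically irreducible.
Indeed, over $\Fbar$ the intersection of their Galois closures is unramified over
$\BP^1$, and hence trivial. The second is Castelnuovo's
inequality~\cite[Theorem~3.11.3]{Stichtenoth}: a function field that is the
compositum of subfields of genera $g_1,g_2$, over which it has degrees $n_1,n_2$,
has genus at most
\[
n_1g_1+n_2g_2+(n_1-1)(n_2-1).
\]

Our freedom in choosing degrees comes from the next lemma. It rests on the
theorem of Deuring and Waterhouse~\cite[Theorem~4.1]{Waterhouse} that, for a
power $Q$ of~$p$, every integer $M$ with $|M-Q-1|\le2\sqrt Q$ and
$M\not\equiv1\bmod p$ is the number of points on an elliptic curve over~$\BF_Q$.

\begin{lemma}
\label{L:subgroup}
Let $Q\ge16$ be a power of $p$, and let $K$ be a real number with $1\le K\le Q$.
There is an elliptic curve $E$ over $\BF_Q$ such that $E(\BF_Q)$ has a subgroup
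whose order $k$ satisfies $K/6\le k\le K$.
\end{lemma}

\begin{proof}
Let $j\le2\sqrt Q$ be a positive integer. The Hasse interval contains two
consecutive multiples of~$j$. They cannot both be $1$ modulo~$p$, since then $p$
would divide $j$ and hence both of them. So some elliptic curve has a number of
points $M$ divisible by~$j$, and its group of points has subgroups of orders $j$
and $M/j$. Also $Q/2\le M\le2Q$, because $Q\ge16$.

If $K\le2\sqrt Q$, take $k=j=\lfloor K\rfloor$. Otherwise take
$j=\lceil2Q/K\rceil$ and $k=M/j$. In this case $j\le2\sqrt Q$ and
$2Q/K\le j\le3Q/K$, so $K/6\le k\le K$.
\end{proof}

\section{Improving the lower bound for large genus}
\label{S:large}

The goal of this section is Theorem~\ref{T:linear}. We fill the gaps between the
curves $T_i$ by taking fiber products with the following covers.

\begin{theorem}
\label{T:cover}
Suppose $n\ge2$, and let $K$ be a real number with $1\le K\le q/2$. There are a
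curve $Y$ over $\BF_q$ of genus at most $8Ks$ and a separable map $Y\to\BP^1$ of
degree at most $4K$, unramified over $0$ and~$\infty$, such that at least $Kq/33$
rational points of $Y$ lie over~$\BF_q^*$.
\end{theorem}

\begin{proof}
If $q\le64$ we can take $Y=\BP^1$, because then $q-1\ge q^2/66\ge Kq/33$. So
assume that $q>64$; in particular, $s>8$.

Choose an elliptic curve $E$ over $\BF_q$ and a subgroup
$\Lambda\subseteq E(\BF_q)$ of order $k$, with $K/6\le k\le K$. Let
$\varphi\colon E\to E_1=E/\Lambda$ be the quotient isogeny, which is \'etale, and
let $\xi\colon E_1\to\BP^1$ be the quotient by $\pm1$. The branch locus $B$ of
$\xi$ has at most four geometric points, and we choose the coordinate on $\BP^1$
so that $\infty\notin B$. The map $\psi=\xi\circ\varphi$ is Galois with group
$G=\Lambda\rtimes\{\pm1\}$, and its branch locus is~$B$.

Let $\sigma$ be the automorphism $x\mapsto x^s$ of $\Fbar$, and let $E^\sigma$,
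$\Lambda^\sigma$, $\psi^\sigma$, $G^\sigma$, and $B^\sigma$ be the conjugate
objects. Applying $\sigma$ to coordinates gives a group isomorphism
$P\mapsto\sigma P$ from $E(\Fbar)$ to $E^\sigma(\Fbar)$. It commutes with the
action of the Galois group of $\BF_q$, takes $\Lambda$ to $\Lambda^\sigma$, and
satisfies $\psi^\sigma(\sigma P)=\psi(P)^s$.

For $a\in\BF_q^*$ and $b\in\BF_q$ consider the polynomials
\[
\alpha(t)=t^r+at+b\text{\qquad and\qquad}\beta(t)=a^st^s+t+b^s,
\]
which satisfy
\begin{equation}
\label{E:agree}
\alpha(t)^s-\beta(t)=t^q-t.
\end{equation}
Over $\Fbar$ they define Galois covers $\BP^1\to\BP^1$ branched only
over~$\infty$. The Galois groups consist of the translations by the group $U$ of
roots of $t^r+at$ and by the group $U'$ of roots of $a^st^s+t$, respectively.

We now choose $a$ and $b$. Each $t\in\BF_q^*$ is a root of $t^r+at$ for exactly
one $a\in\BF_q^*$, so we can choose $a$ with $\#(U\cap\BF_q)\le2$.
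Equation~\eqref{E:agree} with $b=0$ shows that $U\cap U'\subseteq\BF_q$, and
therefore
\begin{equation}
\label{E:sum}
\#(U+U')\ge rs/2>4r.
\end{equation}
Next, put
\[
S=\bigl\{(t,Q)\in\BF_q\times E_1(\BF_q):\ \xi(Q)=\alpha(t)\notin B\bigr\}.
\]
At most six points $Q$ have $\xi(Q)\in B\cup\{\infty\}$. For every other rational
point $Q$ and every $t\in\BF_q$, the pair $(t,Q)$ lies in $S$ for exactly one
value of~$b$. So we can choose $b$ with $\#S\ge\#E_1(\BF_q)-6$.

Let $W$ be the cover of the $t$-line given by the triples $(t,P,P')$ with
$P\in E$, $P'\in E^\sigma$, and
\[
\psi(P)=\alpha(t),\qquad\psi^\sigma(P')=\beta(t).
\]
We claim that $W$ is geometrically irreducible. The maps $\psi$ and $\alpha$ have
disjoint branch loci, so the first equation defines a Galois extension $L_1$ of
$\Fbar(t)$ with group~$G$. Likewise the second defines a Galois extension $L_2$
with group $G^\sigma$. We must show that the field $M=L_1\cap L_2$ is equal to
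$\Fbar(t)$.

Suppose it is not. As a subfield of $L_1$, the field $M$ is the pullback along
$\alpha$ of a nontrivial subcover of~$\psi$, whose branch locus is a nonempty
subset $B_1$ of~$B$. Since $\infty\notin B_1$ and $\alpha$ is \'etale over the
affine line, the branch locus of $M$ in the $t$-line is exactly
$\alpha^{-1}(B_1)$. For the same reason it is equal to $\beta^{-1}(B_2)$ for some
$B_2\subseteq B^\sigma$. This branch locus is therefore a nonempty set of at most
$4r$ points of the affine line that is stable under translation by both $U$
and~$U'$. That contradicts~\eqref{E:sum}, and the claim follows.

Thus $W$ is a curve over $\BF_q$, Galois over the $t$-line with group
$G\times G^\sigma$. Let $Y$ be its quotient by $\Lambda$, where
$\lambda\in\Lambda$ acts by
\[
(t,P,P')\mapsto(t,\ P+\lambda,\ P'+\sigma\lambda).
\]
The map from $Y$ to the $t$-line is separable of degree $4k\le4K$.

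To bound the genus of $Y$, let $Z=W/(\Lambda\times\Lambda^\sigma)$. The group
$\Lambda\times\Lambda^\sigma$ acts freely on $E\times E^\sigma$ and hence on~$W$,
so $Y\to Z$ is \'etale of degree~$k$. The curve $Z$ is the fiber product of two
double covers $Z_1$ and $Z_2$ of the $t$-line, namely the pullbacks of $\xi$
along $\alpha$ and of $\xi^\sigma$ along~$\beta$. These have degrees $r$ and $s$
over $E_1$ and $E_1^\sigma$, so Castelnuovo's inequality gives $g(Z_1)\le2r-1$
and $g(Z_2)\le2s-1$. Applying it again, we find that
\[
g(Z)\le2g(Z_1)+2g(Z_2)+1\le8s,
\]
and so $g(Y)=1+k\bigl(g(Z)-1\bigr)\le8Ks$.

Finally we count points. Let $(t,Q)\in S$. By~\eqref{E:agree} we have
$\beta(t)=\alpha(t)^s\notin B^\sigma$, so the fiber product that defines $W$ is
\'etale over~$t$, and the geometric points of $W$ over $t$ are exactly the
triples satisfying the two equations. For each $\mu\in\Lambda^\sigma$ consider
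the set
\[
\bigl\{(t,\ P,\ \sigma P+\mu):\ P\in E(\Fbar),\ \varphi(P)=Q\bigr\}.
\]
It lies on $W$, because
$\psi^\sigma(\sigma P+\mu)=\psi(P)^s=\alpha(t)^s=\beta(t)$. It is a single
$\Lambda$-orbit, and it is Galois stable because $t$, $Q$, and $\mu$ are
rational. So it is a rational point of~$Y$. Different choices of $(t,Q,\mu)$ give
different orbits, and hence $\#Y(\BF_q)\ge k\cdot\#S$.

Since $\#S>2$, at least two values of $t$ occur in~$S$, and $Y$ is unramified
over them. Move two such values to $0$ and $\infty$ by an automorphism of $\BP^1$
over~$\BF_q$. At most $8k$ points of $Y$ lie over these, so the number of
rational points over $\BF_q^*$ is at least
\[
k\bigl(\#E_1(\BF_q)-14\bigr)\ge k\bigl((\sqrt q-1)^2-14\bigr)\ge kq/2\ge Kq/12.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{T:linear}}]
If $g<88s$ then $gr/3000<q$, and there is nothing to prove. Otherwise set
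$L=g/(88s)$, choose $i$ with $d_i\le L<d_{i+1}$, and let $K=L/d_i$. Then
$1\le K\le q/2$, so Theorem~\ref{T:cover} provides a cover $Y\to\BP^1$. Its
branch locus is disjoint from that of $T_i\to\BP^1$, so the fiber product $X$ of
the two covers is a curve. By Castelnuovo's inequality,
\[
g(X)\le d_i\cdot8Ks+4K\cdot3sd_i+4Kd_i\le22sL=g/4.
\]
Every rational point of $Y$ over $\BF_q^*$ splits completely in~$X$. Therefore
Lemma~\ref{L:raise} gives
\[
N_q(g)\ge\#X(\BF_q)\ge d_iKq/33=gr/2904.\qedhere
\]
\end{proof}

\section{Improving the lower bound for small genus}
\label{S:small}

Theorem~\ref{T:linear} says nothing about $\Delta_q(g)$ until $g$ exceeds a
constant multiple of~$s$. Below that point we use the following three bounds.

\begin{theorem}
\label{T:small}
Let $g\ge1$.
\begin{itemize}
\item[\textup{(a)}] If $q=r^2$ is an odd square, $K$ is a real number with
$144\le K\le r$, and $g\ge8K$, then $\Delta_q(g)\ge Kr/12$.
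\item[\textup{(b)}] If $u$ is a power of $p$ with $p\le u\le s$, and
$g\ge2(p-1)u$, then $\Delta_q(g)\ge(p-1)ur$.
\item[\textup{(c)}] For every $q$ we have
$\Delta_q(g)\gg\min\bigl(\sqrt{gq},\,q\bigr)$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of \textup{(a)}]
Apply Lemma~\ref{L:subgroup} over $\BF_r$, and let $E/\BF_r$ be the quadratic
twist of the resulting curve. If $\pi$ denotes the $r$-power Frobenius of~$E$,
then $\ker(\pi+1)\subseteq E(\BF_q)$ contains a subgroup $\Lambda$ of order $k$,
where $24\le K/6\le k\le K$. The \'etale isogeny
$\varphi\colon E\to E_1=E/\Lambda$ is defined over~$\BF_r$.

Suppose $P$ is a geometric point of $E$ with $\varphi(P)\in E_1(\BF_r)$. Then
$(\pi-1)P\in\Lambda$, so $(\pi^2-1)P=0$. Thus all $k$ points above each point of
$E_1(\BF_r)$ are rational over~$\BF_q$.

Write $E_1$ as $y^2=F(x)$ with $F\in\BF_r[x]$ a monic cubic, and let
$w=x\circ\varphi$. Let $\chi$ be the quadratic character of $\BF_q$, and for
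$a\in\BF_r$ put
\[
S_a=\sum_{P\in E(\BF_q)\smallsetminus\Lambda}\chi\bigl(w(P)-a\bigr).
\]
If $F(a)\ne0$, then $w-a$ has $2k$ simple zeros, so the double cover $C_a$ of $E$
defined by $z^2=w-a$ has genus $k+1$. The points of $\Lambda$ split in this
cover, because $(x-a)/(y/x)^2$ takes the value $1$ at the origin of~$E_1$. Hence
\[
\#C_a(\BF_q)\ge\#E(\BF_q)+S_a\ge q+1-2r+S_a.
\]

We average over~$a$. For $w_0\in\BF_q$ we have
\[
\sum_{a\in\BF_r}\chi(w_0-a)=
\begin{cases}
r-1&\text{if $w_0\in\BF_r$;}\\
-1&\text{otherwise.}
\end{cases}
\]
The first case holds because every element of $\BF_r$ is a square in~$\BF_q$. In
the second case, taking norms turns the sum into the sum of the quadratic
character of $\BF_r$ over the values of a monic irreducible quadratic, and that
sum is~$-1$. It follows that
\[
\sum_{a\in\BF_r}S_a\ge(r-1)\,k\,\bigl(\#E_1(\BF_r)-1\bigr)-\#E(\BF_q).
\]
Each of the at most three roots of $F$ contributes at most $\#E(\BF_q)$ to the
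left side. Since $r\ge144$, we obtain
\[
\sum_{a\in\BF_r,\ F(a)\ne0}S_a\ge k(r-1)(r-2\sqrt r)-4(r+1)^2
\ge\bigl(\tfrac45k-5\bigr)r^2>0.
\]
So for some $a$ with $F(a)\ne0$ we have $S_a\ge(\frac45k-5)r$, and then
\[
\#C_a(\BF_q)-(q+1)\ge\bigl(\tfrac45k-7\bigr)r\ge kr/2\ge Kr/12.
\]
The genus of $C_a$ is at most $2K\le g/4$, so Lemma~\ref{L:raise} applies.
\end{proof}

The curves in the next proof belong to the family studied in~\cite{GV}
and~\cite{BHMSSV}, and the use of their large automorphism groups comes from
those papers. For even $n$ they are well-known maximal curves. We give a direct
argument that covers all~$n$.

\begin{proof}[Proof of \textup{(b)}]
Choose $a\in\BF_q^*$, with $a\notin\BF_r$ if $n$ is even, and let
\[
f(x)=a^sx^{s+1}-ax^{r+1}.
\]
Then $f$ has degree $s+1$, so the curve $X$ given by $y^p-y=f(x)$ has genus
$(p-1)s/2$. Let $\Tr$ be the trace from $\BF_q$ to~$\BF_p$. For $x\in\BF_q$ we
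have $(ax^{r+1})^s=a^sx^{s+1}$, so $\Tr f(x)=0$. Thus every point of $\BF_q$
splits completely in~$X$.

For $b\in\BF_q$ the polynomial $f(x+b)-f(x)-f(b)$ is additive, so it can be
written as $h_0^p-h_0+\lambda x$ with $h_0\in\BF_q[x]$ and $\lambda\in\BF_q$. Its
values on $\BF_q$ have trace zero, which forces $\lambda=0$. As $\Tr f(b)=0$ too,
we have $f(x+b)-f(x)=h^p-h$ for some $h\in\BF_q[x]$. The resulting maps
$(x,y)\mapsto(x+b,y+h(x))$ form a group of $\BF_q$-automorphisms of~$X$. This
group is a central extension of the additive group of $\BF_q$ by the group
$\Gamma_0$ of order $p$ generated by $(x,y)\mapsto(x,y+1)$.

The commutator is an alternating form on the $n$-dimensional $\BF_p$-space
$\BF_q$, so it has a totally isotropic subspace of order~$s$. The preimage of
this subspace is abelian of order $ps$. On it the $p$-th power map is a
homomorphism to $\Gamma_0$, whose kernel is an elementary abelian group of order
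at least $s$ that contains~$\Gamma_0$. Put $v=s/u$. Since $pv\le s$, this kernel
has a subgroup $\Gamma\supseteq\Gamma_0$ of order~$pv$. We consider the curves
$X/H$, where $H$ runs through the complements of $\Gamma_0$ in~$\Gamma$.

First we compute their genus. An element $\gamma\in\Gamma\smallsetminus\Gamma_0$
fixes only the point at infinity of~$X$. Let $i(\gamma)$ be the valuation of
$\gamma\tau-\tau$, where $\tau$ is a uniformizer there. We have $i(\gamma)\ge2$
because $\gamma$ has order~$p$. By \cite[Chapter~IV, Proposition~3]{Serre}, the
average of $i$ over the coset $\gamma\Gamma_0$ is the corresponding number for a
nontrivial translation of the $x$-line, which is~$2$. So $i(\gamma)=2$, and the
Riemann--Hurwitz formula reads
\[
(p-1)s-2=v\bigl(2g(X/H)-2\bigr)+2(v-1).
\]
Hence $g(X/H)=(p-1)u/2\le g/4$.

Next we count points. The curve $X/\Gamma$ is the projective line with coordinate
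$z=L(x)$, where $L$ is the monic additive polynomial of degree $v$ whose roots
form the image of $\Gamma$ in~$\BF_q$. Each $z\in\BF_q$ has a Frobenius element
$\gamma_z\in\Gamma$. The curve $X/H$ has $p$ rational points over $z$ if
$\gamma_z\in H$, and none otherwise. For the $q/v$ values $z\in L(\BF_q)$ we have
$\gamma_z=1$. For the other values we have $\gamma_z\notin\Gamma_0$, so
$\gamma_z$ lies in a proportion $1/p$ of the complements~$H$. Including the point
at infinity, the average of $\#(X/H)(\BF_q)$ is therefore
\[
1+p\cdot\frac qv+\Bigl(q-\frac qv\Bigr)=q+1+(p-1)ur.
\]
Some $H$ gives at least this many points, and we apply Lemma~\ref{L:raise}.
\end{proof}

The last bound follows from the standard method of moments, which is also used,
at Serre's suggestion, in~\cite[\S3]{BHLR}.

\begin{proof}[Proof of \textup{(c)}]
We first check that
\begin{equation}
\label{E:basic}
\Delta_q(g)\ge\sqrt q/2\text{\qquad for all $g\ge1$.}
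\end{equation}
One of $\lfloor2\sqrt q\rfloor$ and $\lfloor2\sqrt q\rfloor-1$ is prime to~$p$,
so there is an elliptic curve $E$ with at least $q+1+\sqrt q/2$ points. Together
with Lemma~\ref{L:raise}, this leaves only $g=2$ and $g=3$. If $q$ is odd, write
$E$ as $y^2=F(x)$ with $F$ cubic. There is an irreducible polynomial $f$ of
degree $g-1$ that does not divide~$F$; for $g=2$ this holds because
$\#E(\BF_q)>q+1$. The cover $z^2=f(x)$ of $E$ has genus~$g$, and it or its
quadratic twist has at least as many points as~$E$. If $q$ is even, then
\[
\sum_{a\in\BF_q}\Bigl(\sum_{x\in\BF_q}(-1)^{\Tr(x^{2g+1}+ax)}\Bigr)^2=q^2,
\]
so some curve $y^2+y=x^{2g+1}+ax+b$ has at least $q+1+\sqrt q$ points. This
proves~\eqref{E:basic}.

Now let $h=\lfloor\min(g/4,q/64)\rfloor$. If $h=0$ then~\eqref{E:basic} is
enough, so assume that $h\ge1$; then $h\ge\min(g,q)/128$. Let $\theta$ be the
quadratic character of $\BF_q$ if $q$ is odd, and let $\theta(z)=(-1)^{\Tr z}$ if
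$q$ is even. For a polynomial $f$ put $S(f)=\sum_{x\in\BF_q}\theta(f(x))$.

Choose $f$ at random among the monic polynomials of degree $2h+1$. Its values at
any $2h$ distinct points are independent and uniformly distributed. The odd
powers of $\theta$ have mean zero and $\theta^2$ has mean at least $2/3$, so
every term in the expansion of $S(f)^{2h}$ has nonnegative mean. Keeping only the
terms in which $h$ distinct points each occur twice, we see that the mean of
$S(f)^{2h}$ is at least
\[
\binom qh\frac{(2h)!}{2^h}\Bigl(\frac23\Bigr)^h
\ge\Bigl(\frac qh\Bigr)^h\Bigl(\frac{2h}{e}\Bigr)^{2h}3^{-h}
=\Bigl(\frac{4hq}{3e^2}\Bigr)^h.
\]
Thus $|S(f)|\ge\frac25\sqrt{hq}$ for some~$f$.

If $q$ is even, take the curve $y^2+y=f(x)$, which has $q+1+S(f)$ points. If $q$
is odd, write $f=f_0f_1^2$ with $f_0$ squarefree and take the curve $y^2=f_0(x)$.
It has $q+1+S(f_0)$ points, and $|S(f_0)-S(f)|\le\deg f_1\le h\le\sqrt{hq}/8$. In
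both cases the curve has genus at most $h\le g/4$, and it or its quadratic twist
has at least $q+1+\frac14\sqrt{hq}$ points. Lemma~\ref{L:raise} completes the
proof.
\end{proof}

\section{Combining the bounds}
\label{S:combine}

\begin{proof}[Proof of Theorem~\textup{\ref{T:main}}]
The upper bounds are Weil's, and for the lower bounds we may assume that $g\ge1$.
We have $N_q(g)\gg gr$ for every~$q$, by Theorem~\ref{T:linear} if $n\ge2$ and by
the second bound in~\eqref{E:old} if $n=1$. Since $q=rs$, there is an absolute
constant $C\ge1$ such that
\[
\Delta_q(g)\gg gr\text{\qquad whenever $g\ge Cs$.}
\]
As $r=\sqrt q$ for square $q$ and $r\ge\sqrt{q/p}$ in general, this proves both
statements when $g\ge Cs$. From now on suppose that $g<Cs$.

For statement~(b) it is enough to show that $\Delta_q(g)\gg gr/p$. Suppose first
that $g<2p(p-1)$. Then $\sqrt{gq}\ge gr/(p\sqrt2)$ and $q\ge gr/C$, so
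Theorem~\ref{T:small}(c) gives what we want. Otherwise, let $u$ be the largest
power of $p$ with $p\le u\le s$ and $2(p-1)u\le g$. Either $u=s>g/C$ or
$2(p-1)pu>g$. In both cases Theorem~\ref{T:small}(b) gives
\[
\Delta_q(g)\ge(p-1)ur\gg gr/p.
\]

For even $q$, statement~(a) follows from statement~(b). So let $q=r^2$ be an odd
square, and put $K=\min(g/8,r)$. Since $g<Cr$ we have $K\ge g/(8C)$. If
$K\ge144$, then Theorem~\ref{T:small}(a) gives $\Delta_q(g)\ge Kr/12\gg g\sqrt q$.
If $K<144$, then $g<1152\,C$, and~\eqref{E:basic} gives
$\Delta_q(g)\ge\sqrt q/2\gg g\sqrt q$.
\end{proof}

\end{document}
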